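\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=25mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Order convergence in C*-algebras: completeness, regular extensions, and injectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hamana arranged the regular monotone completion, the maximal regular extension and the injective envelope of a unital C*-algebra in a chain $\overline A\subseteq\widetilde A\subseteq I(A)$, and in 1981 left open whether these inclusions can be proper. We show that each of them can. For separable $A$ the answer is complete: the first inclusion is always an equality, and the second is an equality if and only if $A$ has an essential postliminal ideal. In particular, the regular completion of the CAR algebra is not injective. The first inclusion is proper for the free group factor $L(\mathbb F_2)$ and for every non-injective McDuff factor.

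We also show that the generic dynamics factor, although monotone complete, contains an order Cauchy sequence with no order limit. Finally, we construct an order unit space without atoms whose intervals are directed order compact. This answers a question of Bilokopytov, Roelands, Tiersma, van der Walt, van Gaans and Wortel.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

The Dedekind completion of a commutative unital C*-algebra plays several roles at once. It is generated by monotone limits, it is complete with respect to order convergence, and it is the injective envelope. Without commutativity the self-adjoint part is no longer a lattice, and it is not clear which of these coincidences survive.

Order convergence beyond lattices was recently studied by Bilokopytov, Roelands, Tiersma, van der Walt, van Gaans and Wortel \cite{B}. They proved that monotone completeness and order completeness agree for pervasive Archimedean spaces, and differ for certain ice cream spaces. They also showed that a pervasive C*-algebra is commutative. The noncommutative case is thus left undecided.

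That case is tied to an older problem. A \emph{regular extension} of a C*-algebra $A$ is a C*-algebra in which $A$ is supremum-dense. Wright \cite{W} constructed the regular $\sigma$-completion $\widehat A$. Hamana \cite{H2} constructed the regular monotone completion $\overline A$ and the maximal regular extension $\widetilde A$, and placed all three in the injective envelope:
\[A\subseteq\widehat A\subseteq\overline A\subseteq\widetilde A\subseteq I(A).\]
He proved that $\overline A=I(A)$ for postliminal $A$, and left open whether the last two inclusions can be proper. A non-injective von Neumann algebra shows that at least one of them can, without revealing which. We know of no subsequent answer.

Our first group of results settles the separable case. For every separable unital $A$ we have $\widehat A=\widetilde A$, and this algebra is order complete (Theorem~\ref{sep}). It is injective only if $A$ has an essential postliminal ideal (Theorem~\ref{main}). Hence no simple infinite-dimensional separable unital C*-algebra, nuclear or not, is supremum-dense in its injective envelope.

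The second group concerns algebras that are already monotone complete. A von Neumann algebra $M$ is injective if and only if $M\vt R$ has no proper regular extension, where $R$ is the hyperfinite $\mathrm{II}_1$ factor (Theorem~\ref{vn}). The free group factor $L(\mathbb F_2)$ also has a proper regular extension (Example~\ref{free}). The generic dynamics factor is not even order complete (Theorem~\ref{gd}). Consequently, none of the implications
\[\text{injective}\Rightarrow\text{no proper regular extension}\Rightarrow\text{order complete}\Rightarrow\text{monotone complete}\]
can be reversed for C*-algebras.

Section~\ref{s2} collects the preliminaries and describes $\widetilde A$ in terms of cuts. Separable algebras are treated in Section~\ref{s3}, and monotone complete ones in Section~\ref{s4}. Section~\ref{s5}, which is independent of the others, gives a negative answer to \cite[Question~4.32]{B} on compactness and atoms.

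\section{Regular extensions}\label{s2}

\subsection{Order-theoretic preliminaries}

We use the terminology of \cite{B}. A subspace $E$ of an ordered vector space $F$ is \emph{supremum-dense} if every element of $F$ is the supremum of a subset of $E$. A net $(x_\alpha)$ \emph{order converges} to $x$ if there is a set $P$ with $\bigwedge P=0$ such that, for each $p\in P$, eventually $\pm(x_\alpha-x)\le p$. The convergence is \emph{directed} if $P$ can be chosen downward directed. A net is \emph{order Cauchy} if $x_\alpha-x_\beta$ order converges to $0$. A space is \emph{order complete} if all its order Cauchy nets order converge.

We need the following facts about Archimedean spaces; see \cite[Lemmas~2.11 and~2.17, Proposition~2.13]{B}. We also use their order duals.
\begin{itemize}
\item[(O1)] If $\bigwedge P=\bigwedge Q=0$, then $\bigwedge(P+Q)=0$.
\item[(O2)] Let $Q\ne\varnothing$ have a nonempty set $Q^{\downarrow}$ of lower bounds. Then $\bigwedge(Q-Q^{\downarrow})=0$, and $Q-c\subseteq Q$ implies $c\le0$.
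\item[(O3)] A net is order Cauchy if and only if $\bigwedge(U-L)=0$, where $U$ and $L$ are its sets of eventual upper and lower bounds.
\end{itemize}
When $E\subseteq F$ is understood and $x\in F$, we write
\[L_x:=\{a\in E:a\le x\},\qquad U_x:=\{a\in E:a\ge x\}.\]
We call $x$ \emph{tight} over $E$ if $\bigwedge(U_x-L_x)=0$ in $E$.

\begin{lemma}\label{dense}
A majorizing subspace $E$ of an Archimedean space $F$ is supremum-dense if and only if $L_x\le0$ implies $x\le0$, for every $x\in F$. In this case every element of $F$ is tight over $E$.
\end{lemma}
\begin{proof}
Necessity is clear. For sufficiency, let $y\ge L_x$. Every $a\in L_{x-y}$ satisfies $L_x+a\subseteq L_x$, and so $a\le0$ by (O2). Hence $x\le y$.

For the last claim, let $c\in E$ and $c\le U_x-L_x$. If $u\in U_x$, then $u-c\ge L_x$, so $u-c\in U_x$. By (O2), $c\le0$.
\end{proof}

All C*-algebras are unital, subalgebras contain the unit, and ideals are closed. Order-theoretic terms refer to self-adjoint parts. We abbreviate ``unital completely positive'' to \emph{ucp}. Recall that a ucp extension of a $*$-homomorphism defined on $A$ is an $A$-bimodule map.

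Suppose that $A\subseteq B$, and that a state $\psi$ on $B$ extends a state on $A$ with GNS triple $(\sigma,H,\xi)$. Compressing the GNS representation of $\psi$ to $H$ gives a ucp extension $\Phi\colon B\to B(H)$ of $\sigma$ with
\begin{equation}\label{compress}
\ip{\Phi(x)\sigma(a)\xi}{\sigma(a)\xi}=\psi(a^*xa),\qquad a\in A,\ x\in B.
\end{equation}

\begin{lemma}\label{states}
Let $A\subseteq B$ be C*-algebras.
\begin{itemize}
\item[(i)] If $\mathcal N\subseteq B_{\sa}$ is a wedge and $L_x\le0$ for all $x\in\mathcal N$, then every state on $A$ extends to a state on $B$ which is nonpositive on $\mathcal N$.
\item[(ii)] Let $\bigwedge P=0$ in $A$, let $l\in A_{\sa}$ with $l\not\le0$, and let $\eps>0$. There are $b\in P$ and a pure state $\varphi$ on $A$ with $\varphi(l)>0$ and $\varphi(b)<\eps$.
\end{itemize}
\end{lemma}
\begin{proof}
(i): The wedge $B_+-\mathcal N$ meets $A$ only in positive elements, and $1$ is an order unit for it. Apply Krein's extension theorem.

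(ii): Since $\eps l/\|l\|$ is not a lower bound of $P$, there are $b\in P$ and a pure state $\varphi$ with $0\le\varphi(b)<\eps\varphi(l)/\|l\|$.
\end{proof}

\subsection{The maximal regular extension}

The injective envelope $I(A)$ is a monotone complete C*-algebra containing $A$. We use the following results of Hamana; see \cite{H1} and \cite[Theorem~3.1]{H2}.
\begin{itemize}
\item[(H1)] $I(A)$ is injective, and no smaller C*-algebra between $A$ and $I(A)$ is injective. In particular, for every $B\supseteq A$ the identity of $A$ extends to a ucp map $B\to I(A)$.
\item[(H2)] A ucp map on $I(A)$ which extends a faithful representation of $A$ is a complete order embedding.
\item[(H3)] Every regular extension of $A$ embeds in $I(A)$ over $A$, and $I(A)$ contains a largest regular extension $\widetilde A$. The closures $\widehat A$ and $\overline A$ of $A$ in $I(A)$ under limits of bounded monotone sequences and nets, respectively, are C*-subalgebras of $\widetilde A$.
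\end{itemize}
By Lemma~\ref{dense}, being a regular extension is a transitive relation. Since $I(\widetilde A)=I(A)$, the algebra $\widetilde A$ has no proper regular extension.

The description of $\widetilde A$ below is close to Hamana's construction. We prove it in the form that we need.

\begin{lemma}\label{square}
Let $x\in I(A)$ and $b\in A_{\sa}$. If $b\ge a^*x+x^*a-a^*a$ for every $a\in A$, then $b\ge x^*x$.
\end{lemma}
\begin{proof}
Extend each irreducible representation $\sigma$ of $A$ to a ucp map $\Phi_\sigma$ on $I(A)$. Given a vector $\xi$, Kadison's transitivity theorem provides $a\in A$ with $\sigma(a)\xi=\Phi_\sigma(x)\xi$. The hypothesis gives $\ip{\sigma(b)\xi}{\xi}\ge\|\Phi_\sigma(x)\xi\|^2$. Thus $\bigoplus_\sigma\Phi_\sigma$ maps $\left(\begin{smallmatrix}b&x^*\\x&1\end{smallmatrix}\right)$ to a positive matrix. By (H2) this matrix is itself positive.
\end{proof}

\begin{proposition}\label{tight}
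An element of $I(A)_{\sa}$ belongs to $\widetilde A$ if and only if it is tight over $A$. Consequently, every ucp map $B\to I(A)$ extending the identity of $A$ sends the tight elements of $B$ into $\widetilde A$.
\end{proposition}
\begin{proof}
Necessity follows from Lemma~\ref{dense}. Let $V$ be the set of tight elements of $I(A)_{\sa}$. We show that $W:=V+iV$ is a regular extension of $A$.

By (O1), $V$ is a real subspace containing $A_{\sa}$. It is norm closed, since $\|x-y\|\le\eps$ implies $U_x-L_x\supseteq U_y-L_y+2\eps$. Also, $c^*Vc=V$ for invertible $c\in A$. Taking $c=a\pm t$ for large $t>0$ and subtracting, we get $a^*x+xa\in V$ for $a\in A$ and $x\in V$. Replacing $a$ by $ia$ shows that $W$ is an $A$-bimodule.

Let $\mathcal N:=\{x\in V:L_x\le0\}$. Each $x\in\mathcal N$ is a lower bound of $U_x-L_x$, so (O1) shows that $\mathcal N$ is a wedge. It is invariant under conjugation by unitaries of $A$. Extend each pure state of $A$ as in Lemma~\ref{states}(i). The unitaries act transitively on the unit sphere of an irreducible representation, so the corresponding maps \eqref{compress} are nonpositive on $\mathcal N$. By (H2), $\mathcal N\le0$. Hence $A_{\sa}$ is supremum-dense in $V$.

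Let $x\in W$. The set $S:=\{a^*x+x^*a-a^*a:a\in A\}$ lies in $V$, and $S\le x^*x$. Put $L:=\bigcup_{s\in S}L_s\subseteq L_{x^*x}$. Every upper bound of $L$ in $A$ dominates $S$, and so dominates $x^*x$ by Lemma~\ref{square}. By (O2), $x^*x$ is tight. Polarization now shows that $W$ is a C*-algebra.

The last claim holds because such a ucp map can only enlarge $L_x$ and $U_x$.
\end{proof}

\begin{corollary}\label{chain}
Each of the following conditions implies the next one:
\begin{itemize}
\item[(i)] $A$ is injective;
\item[(ii)] $A$ has no proper regular extension;
\item[(iii)] $A$ is order complete;
\item[(iv)] $A$ is monotone complete.
\end{itemize}
Moreover, every von Neumann algebra is order complete.
\end{corollary}
\begin{proof}
(i)$\Rightarrow$(ii) follows from (H3), and (iii)$\Rightarrow$(iv) is \cite[Corollary~2.21]{B}.

Let $L$ and $U$ be the sets of eventual bounds of an order Cauchy net. By (O3), any $x\in A$ with $L\le x\le U$ is its order limit. In a von Neumann algebra, a weak* cluster point of a bounded tail is such an element. In general, a cluster point in $A^{**}$ lies between $L$ and $U$, and so is tight. Its image in $I(A)$ lies in $\widetilde A$, which proves (ii)$\Rightarrow$(iii).
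\end{proof}

\section{Separable C*-algebras}\label{s3}

\subsection{Monotone sequences generate the maximal regular extension}

\begin{theorem}\label{sep}
If $A$ is separable, then $\widehat A=\overline A=\widetilde A$. In particular, $\widehat A$ is order complete and has no proper regular extension.
\end{theorem}
\begin{proof}
Fix $x\in\widetilde A$ with $\|x\|\le1$. It is enough to show that $xx^*\in\widehat A$. For a projection $r\in\widehat A$ put $\nu(r):=\operatorname{dist}(xr,\widehat A)$. Recall that $\widehat A$ contains the range projections of its positive elements.

We first show that every nonzero projection $p\in\widehat A$ dominates nonzero projections $r\in\widehat A$ with $\nu(r)$ arbitrarily small. Let
\[P:=\{b\in A_{\sa}:b\ge(x-a)^*(x-a)\text{ for some }a\in A\}.\]
If $c\in A$ is a lower bound of $P$, then $c\le(x-a)^*(x-a)$ for all $a\in A$, by regularity. Lemma~\ref{square} gives $U_{x^*x}-c\subseteq U_{x^*x}$, and so $c\le0$. Thus $\bigwedge P=0$ in $A$.

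Let $0<\eps\le\frac12$. By regularity there is $l\in A_{\sa}$ with $l\le p-1+\eps^2$ and $l\not\le0$. Lemma~\ref{states}(ii) provides a state $\varphi$ and $b\in P$ such that $g:=b+\eps^2-l$ satisfies $\varphi(g)<2\eps^2$. For some $a\in A$ we have
\[g\ge(x-a)^*(x-a)+1-p.\]
The range projection $q$ of $(2\eps^2-g)_+$ is nonzero, and both $\|(x-a)q\|$ and $\|(1-p)q\|$ are at most $\sqrt2\eps$. In particular, $qpq\ge\frac12q$. Taking the inverse in $q\widehat Aq$, let $c:=(qpq)^{-1}qp$. Then $\|c\|\le\sqrt2$, the element $r:=pqc$ is a nonzero projection below $p$, and
\[\nu(r)\le\|(xpq-aq)c\|\le4\eps.\]

Next, fix $\eps>0$. We construct orthogonal projections $r_j\in\widehat A$ with $\sum_jr_j=1$ and $\nu(r_j)<2^{-j}\eps$. Let $(l_j)$ be dense in $A_{\sa}$, and let $q_j$ be the range projection of $(l_j)_+$. Given $r_1,\dots,r_{j-1}$, put $p_j:=1-\sum_{i<j}r_i$. Let $s_j\le p_j$ be the range projection of $(p_jq_jp_j-\frac14)_+$. If $s_j=0$, put $r_j:=0$. Otherwise choose $0\ne r_j\le s_j$ with $\nu(r_j)<2^{-j}\eps$. In the latter case $\|q_jr_jq_j\|=\|r_jq_jr_j\|\ge\frac14$.

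Suppose that $p:=1-\sum_jr_j\ne0$. The set of $l\in A_{\sa}$ with $l\le p-\frac78$ and $l\not\le0$ has nonempty interior, so it contains some $l_j$. Then $q_j\ne0$ and $q_j(1-p)q_j\le\frac18q_j$. Since $p_j\ge p$, we get $\|p_jq_jp_j\|\ge\frac78$, and so $r_j\ne0$. But $r_j\le1-p$ gives $\|q_jr_jq_j\|\le\frac18$, a contradiction.

Finally, choose $b_j=b_jr_j\in\widehat A$ with $\|xr_j-b_j\|<2^{-j}\eps$, and let $y:=x-\sum_j(xr_j-b_j)$. Then $\|x-y\|<\eps$ and $yr_j=b_j$. Conjugation preserves monotone suprema in $I(A)$ by \cite[Lemma~2.1]{KP}, so
\[yy^*=\bigvee_n\,\sum_{j\le n}b_jb_j^*\in\widehat A.\]
Letting $\eps\to0$ gives $xx^*\in\widehat A$. The last claim follows from Corollary~\ref{chain}.
\end{proof}

\subsection{Criteria for injectivity of the regular completion}

An element $c\in A_+$ is \emph{abelian} if it has rank at most one in every irreducible representation. The algebra $A$ has an essential postliminal ideal if and only if every nonzero ideal contains a nonzero abelian element. Otherwise $A$ has a nonzero antiliminal ideal $J$, and no nonzero element of $J$ is compact in all irreducible representations. See \cite[Sections~6.1 and~6.2]{P}.

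In the next two lemmas we fix such an ideal $J$. Let $\Omega$ be the set of pure states of $A$ which do not vanish on $J$. It is weak* open in the set of pure states.

\begin{lemma}\label{many}
For every nonempty open $O\subseteq\Omega$ and $N\in\N$, some irreducible representation has $N$ orthonormal vectors whose vector states lie in $O$.
\end{lemma}
\begin{proof}
By Choquet's lemma, open slices form a neighborhood base at an extreme point of a compact convex set. So there is $b\in A_{\sa}$ with $b_+\ne0$ such that all pure states with $\varphi(b)>0$ lie in $O$. If $\sigma$ is irreducible, every unit vector in the range of $\sigma(b_+)$ therefore gives a state in $O$. In particular, $\sigma(J)=0$ implies $\sigma(b_+)=0$, and so $b_+\in J$. Hence some $\sigma(b_+)$ has infinite rank.
\end{proof}

We will force an element of $I(A)$ to have large averages of both signs in every open subset of $\Omega$. Each average is taken over so many orthogonal vectors that it barely notices a perturbation of bounded rank. This leaves the value at any single vector free for the next step. The patching in the proof is the usual quasicentral approximate unit argument, cf.\ \cite{A}.

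\begin{lemma}\label{avg}
Let $O_n\subseteq\Omega$ be nonempty open sets and let $\lambda_n\in\{\pm1\}$, for $n\in\N$. There are integers $N_n$, contractions $v_{n,1},\dots,v_{n,N_n}\in A$ and self-adjoint contractions $y_n\in A$ such that the affine maps
\[T_n(y):=\frac1{N_n}\sum_{i=1}^{N_n}v_{n,i}^*(1-\lambda_ny)v_{n,i}\]
have the following properties.
\begin{itemize}
\item[(i)] $\|T_m(y_n)\|\le\frac12$ whenever $m\le n$.
\item[(ii)] For every $n$ there are an irreducible representation $\sigma$ and unit vectors $\xi_1,\dots,\xi_{N_n}$, with vector states in $O_n$, such that $\|\sigma(v_{n,i})\xi_1-\xi_i\|\le\frac1{100}$ for all $i$.
\end{itemize}
\end{lemma}
\begin{proof}
We apply the formula for $T_m$ also in $A^{**}$ and in representations of $A$. It takes positive values on self-adjoint contractions. Let $\theta_n:=\frac12-\frac16 2^{-n}$. Along with (ii), we maintain two conditions.
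\begin{itemize}
\item[$(a_n)$] $\|T_m(y_n)\|\le\theta_n$ for $m\le n$.
\item[$(b_n)$] For every irreducible representation on a space $H$, every unit vector $\xi\in H$ and every $\lambda\in\{\pm1\}$, there is a self-adjoint contraction $Y\in B(H)$ with $Y\xi=\lambda\xi$ and $\|T_m(Y)\|\le\theta_n$ for $m\le n$.
\end{itemize}
Both hold for $n=0$ with $y_0:=0$. Assume them for $n$, and let $\delta:=(\theta_{n+1}-\theta_n)/2$. Let $F$ consist of $1$ and all $v_{m,i}$, $v_{m,i}^*$ with $m\le n$. Choose an integer $K\ge8\pi/\delta$, and put
\[d:=|F|^K,\qquad N:=N_{n+1}:=108d.\]

\emph{Choice of $y_{n+1}$.} Take $\varphi\in O_{n+1}$. Apply $(b_n)$ to its GNS vector and $\lambda_{n+1}$. Let $Y\in A^{**}$ equal the resulting operator on the direct summand $B(H_\varphi)$, and equal $y_n$ on the complementary summand. Then $\varphi(Y)=\lambda_{n+1}$ and $T_m(Y)\le\theta_n$ for $m\le n$.

By Kaplansky's theorem, $Y$ is a strong limit of self-adjoint contractions $x_\alpha\in A$. Hence $\sum_{m\le n}(T_m(x_\alpha)-\theta_n)_+\to0$ weakly in $A$. Since the $T_m$ are affine, Mazur's theorem gives a convex combination $y_{n+1}$ of the $x_\alpha$ such that
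\begin{equation}\label{old}
\|T_m(y_{n+1})\|\le\theta_n+\delta\qquad(m\le n),
\end{equation}
and such that $h:=\frac12(1+\lambda_{n+1}y_{n+1})$ satisfies $\varphi(1-h)<10^{-4}$.

\emph{Choice of $T_{n+1}$.} Apply Lemma~\ref{many} to $\{\psi\in O_{n+1}:\psi(1-h)<10^{-4}\}$, obtaining $\sigma$ and $\xi_1,\dots,\xi_N$. Let $e_1,\dots,e_N$ be the standard basis of $\C^N$. By Kadison's transitivity theorem, a contraction in $M_N(A)$ maps $\xi_1\otimes e_i$ to $\xi_i\otimes e_1$ for all $i$. Its first row $(w_i)$ satisfies $\sum_iw_iw_i^*\le1$ and $\sigma(w_i)\xi_1=\xi_i$.

Put $v_{n+1,i}:=hw_i$. Then (ii) holds, because $\|\sigma(1-h)\xi_i\|^2<10^{-4}$. Moreover,
\begin{equation}\label{new}
\sum_iv_{n+1,i}v_{n+1,i}^*\le1,\qquad\|T_{n+1}(y_{n+1})\|\le\|2h^2(1-h)\|\le\tfrac8{27}.
\end{equation}
Together with \eqref{old}, this gives $(a_{n+1})$.

\emph{Verification of $(b_{n+1})$.} Fix an irreducible representation on $H$, which we suppress from the notation. Given $\xi$ and $\lambda$, take $Y$ from $(b_n)$. Let $H_j$ be the span of the vectors $f_1\cdots f_j\xi$ with $f_i\in F$, so that $H_0=\C\xi$ and $\dim H_{K-1}\le d$. Every $v\in F$ is block tridiagonal with respect to the decomposition
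\[H=H_0\oplus(H_1\ominus H_0)\oplus\dots\oplus(H_{K-1}\ominus H_{K-2})\oplus H_{K-1}^\perp.\]
Number these summands by $j=0,\dots,K$. Let $k_1$ and $k_2$ act on the $j$-th one as $\cos\frac{\pi j}{2K}$ and $\sin\frac{\pi j}{2K}$, respectively. Each commutator $[k_i,v]$ with $v\in F$ consists of two bands of norm at most $\frac\pi{2K}$, and so has norm at most $\frac\pi K$.

The operator $Z:=k_1Yk_1+k_2y_{n+1}k_2$ is a self-adjoint contraction with $Z\xi=\lambda\xi$. For $m\le n$, the commutator estimate gives
\[\|T_m(Z)\|\le\|k_1T_m(Y)k_1+k_2T_m(y_{n+1})k_2\|+\frac{8\pi}K\le\theta_n+2\delta=\theta_{n+1}.\]
The compression of $Z-y_{n+1}$ to $H_{K-1}^\perp$ is zero. Thus this operator has rank at most $2d$ and trace norm at most $4d$. By \eqref{new}, the map $S\mapsto\sum_iv_{n+1,i}^*Sv_{n+1,i}$ is contractive in the trace norm, and
\[\|T_{n+1}(Z)\|\le\frac8{27}+\frac{4d}N=\frac13\le\theta_{n+1}.\qedhere\]
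\end{proof}

We arrive at the main result of the section. The implication (iv)$\Rightarrow$(i) is essentially due to Hamana \cite{H2}; we include a short proof.

\begin{theorem}\label{main}
For a separable unital C*-algebra $A$ the following conditions are equivalent:
\begin{itemize}
\item[(i)] $A$ is supremum-dense in $I(A)$, that is, $\widetilde A=I(A)$;
\item[(ii)] $\overline A$ is injective;
\item[(iii)] $A$ has an injective regular extension;
\item[(iv)] $A$ has an essential postliminal ideal.
\end{itemize}
\end{theorem}
\begin{proof}
(i)$\Rightarrow$(ii) follows from Theorem~\ref{sep}, (ii)$\Rightarrow$(iii) is trivial, and (iii)$\Rightarrow$(i) follows from (H1) and (H3).

(iv)$\Rightarrow$(i): Let $w\in I(A)_{\sa}$ with $L_w\le0$, and let $c\in A$ be abelian. Every irreducible representation $\sigma$ has a ucp extension $\Phi_\sigma$ with $\Phi_\sigma(cwc)\le0$. Indeed, if $\sigma(c)=0$, any extension will do. Otherwise, apply Lemma~\ref{states}(i) and \eqref{compress} to the state given by a unit vector spanning the range of $\sigma(c)$. By (H2), $cwc\le0$.

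By (iv), the irreducible representations which do not annihilate all abelian elements form a faithful family. In such a representation every line is the range of an abelian element, by unitary conjugation. So all its ucp extensions are nonpositive at $w$. Hence $w\le0$ by (H2), and Lemma~\ref{dense} applies.

(i)$\Rightarrow$(iv): Suppose that (iv) fails, and take $J$ and $\Omega$ as above. Let $(O_n,\lambda_n)$ run through all pairs consisting of a member of a countable base of $\Omega$ and a sign. Apply Lemma~\ref{avg}. Map a weak* cluster point of $(y_n)$ from $A^{**}$ into $I(A)$, using (H1). This gives a self-adjoint contraction $y\in I(A)$ with $\|T_n(y)\|\le\frac12$ for all $n$. We show that $y$ is not tight.

Otherwise, apply Lemma~\ref{states}(ii) to $U_y-L_y$ and a nonzero element of $J_+$. It gives $\varphi\in\Omega$, $u\in U_y$ and $l\in L_y$ with $\varphi(u-l)<\frac12$. Taking $b=u$ or $b=-l$, we obtain a sign $\lambda$ and $b\in A$ with $\lambda y\le b$ and $\varphi(b)<\frac14$.

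Choose $n$ such that $\lambda_n=\lambda$ and $\psi(b)<\frac14$ for all $\psi\in O_n$. Take $\sigma$ and $\xi_i$ from Lemma~\ref{avg}(ii), and extend $\sigma$ to a ucp map $\Phi$ on $I(A)$. Then $\ip{\Phi(1-\lambda y)\xi_i}{\xi_i}>\frac34$ for every $i$. Replacing $\xi_i$ by $\sigma(v_{n,i})\xi_1$ changes this number by at most $\frac4{100}$. Therefore
\[\ip{\Phi(T_n(y))\xi_1}{\xi_1}>\tfrac34-\tfrac4{100}>\tfrac12,\]
a contradiction.
\end{proof}

\begin{corollary}
The regular monotone completion of a simple infinite-dimensional separable unital C*-algebra has no proper regular extension, but is not injective. This applies, in particular, to the CAR algebra.
\end{corollary}

\section{Monotone complete C*-algebras}\label{s4}

If $M$ is monotone complete, then $\overline M=M$ \cite{H2}. Thus any proper regular extension of $M$ shows that $\overline M\ne\widetilde M$.

\subsection{Von Neumann algebras with proper regular extensions}

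Let $D_n:=M_2(\C)^{\otimes n}$, and let $D:=\bigcup_nD_n\subseteq R$. Tensor products with $D$ are algebraic. The next lemma rests on the standard correspondence between matrix-valued completely positive maps and states on matrix algebras.

\begin{lemma}\label{stable}
For every C*-algebra $A$, the space $A\otimes D$ is supremum-dense in $I(A)\otimes D$.
\end{lemma}
\begin{proof}
Put $A':=A\otimes D_n$ and $B:=I(A)\otimes D_n$. Let $w\in B_{\sa}$ with $w\not\le0$. By Lemma~\ref{dense}, it suffices to find $k$ such that $w\otimes1$ dominates some $a\in A'\otimes D_k$ with $a\not\le0$.

Represent $A'$ faithfully on $H$. Let $\mathcal K$ be the set of ucp extensions $B\to B(H)$ of this representation. They are $D_n$-bimodule maps, and so are order embeddings by (H2). Thus the convex set $\{\Phi(w):\Phi\in\mathcal K\}$, which is compact in the weak operator topology, misses $-B(H)_+$. By separation, there are $\xi_1,\dots,\xi_r\in H$ with $\sum_i\|\xi_i\|^2=1$ and
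\begin{equation}\label{separate}
\sum_i\ip{\Phi(w)\xi_i}{\xi_i}>0\qquad\text{for all }\Phi\in\mathcal K.
\end{equation}
Adding zero vectors, we may assume that $r=2^k$.

Suppose that this $k$ does not work. By Lemma~\ref{states}(i), the vector state of $\sum_i\xi_i\otimes e_i$ extends to a state $\psi$ on $B\otimes D_k$ with $\psi(w\otimes1)\le0$. Write its GNS representation as $\sigma\otimes\mathrm{id}$, with cyclic vector $\sum_i\eta_i\otimes e_i$. The formula
\[v\Big(\sum_ia_i\xi_i\Big):=\sum_i\sigma(a_i)\eta_i\qquad(a_i\in A')\]
defines a partial isometry intertwining the two representations of $A'$. So $p:=1-v^*v$ commutes with $A'$. For any $\Phi_0\in\mathcal K$, the map $\Phi:=v^*\sigma(\cdot)v+p\Phi_0(\cdot)p$ belongs to $\mathcal K$. For this map the sum in \eqref{separate} equals $\psi(w\otimes1)\le0$, a contradiction.
\end{proof}

\begin{theorem}\label{vn}
A von Neumann algebra $M$ is injective if and only if $M\vt R$ has no proper regular extension. In particular, every non-injective McDuff factor has a proper regular extension.
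\end{theorem}
\begin{proof}
Put $N:=M\vt R$. If $M$ is injective, then so is $N$, and Corollary~\ref{chain} applies.

For the converse, let $M\subseteq B(H)$ and choose a ucp extension $\Phi\colon I(M)\to B(H)$. We claim that $\Phi(w)\otimes1\in B(H\otimes L^2(R))$ is tight over $N$ for every $w\in I(M)_{\sa}$. Let $L$ and $U$ be the sets of lower and upper bounds of $w\otimes1$ in $M\otimes D$. They also bound $\Phi(w)\otimes1$. By Lemmas~\ref{dense} and~\ref{stable}, $\bigwedge(U-L)=0$ in $M\otimes D$.

The set of lower bounds of $U-L$ in $N$ is convex, weak* closed, and invariant under conjugation by unitaries of $1\otimes D$. Let $y$ belong to this set. Let $E_n\colon N\to M\otimes D_n$ be the expectation given by the trace of $R$. As $k\to\infty$, the averages of $y$ over the unitary groups of $1\otimes(D_n'\cap D_k)$ converge weak* to $E_n(y)$. Hence $E_n(y)\le U-L$, and so $E_n(y)\le0$. Letting $n\to\infty$ gives $y\le0$, which proves the claim.

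Let $\Psi\colon B(H\otimes L^2(R))\to I(N)$ be a ucp map fixing $N$. If $\widetilde N=N$, then $w\mapsto\Psi(\Phi(w)\otimes1)$ takes values in $N$, by Proposition~\ref{tight}. Its composition with $E_0$ is a ucp projection of $I(M)$ onto $M$. Hence $M$ is injective.
\end{proof}

A tensor factor $R$ is not necessary. The next example is in the spirit of Powers' averaging argument \cite{Po}.

\begin{example}\label{free}
Let $M:=L(\mathbb F_2)\subseteq B(\ell_2(\mathbb F_2))$, with trace $\tau$ and free unitary generators $s,t$. Let $z$ be the projection onto the span of the reduced words beginning with $s^{\pm1}$. We show that $z$ gives an element of $\widetilde M\setminus M$.

Let $q\in\{s\}''$ and $q'\in\{t\}''$ be projections. Decomposing $\mathbb F_2$ into cosets of $\langle s\rangle$ and of $\langle t\rangle$, we find
\begin{equation}\label{flat}
\|(1-z)q\|^2=\tau(q),\qquad\|zq'\|^2\le\tau(q').
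\end{equation}
Put $e_n:=t^nqt^{-n}$ and $p_n:=t^nzt^{-n}$. The vectors $e_n-\tau(q)$ are orthogonal in $L^2(M)$, so $e_n\to\tau(q)1$ weak*.

Let $y\in M$ be a lower bound of $U_z-L_z$. Let $b\in\C[\mathbb F_2]$ be invertible in $M$, and put $x:=b^*zb$. Then $b^*yb\le U_x-L_x$. If $n>|g|$, the first letter of $gw$ is the same for all words $w$ beginning with $t^ns^{\pm1}$. So for large $n$ there is $c\in\C[\mathbb F_2]$ with $xp_n=cp_n$ and $\|c\|\le\|b\|_{\ell_1}^2$. By \eqref{flat},
\[\|(x-c)e_n\|\le\eps:=2\|b\|_{\ell_1}^2\tau(q)^{1/2}.\]
Assume that $q\ne0$. For a sufficiently large $C$ we then have
\[\pm(x-\operatorname{Re}c)\le2\eps e_n+C(1-e_n),\]
and so $e_nb^*ybe_n\le4\eps e_n$. Taking traces and letting $n\to\infty$ gives $\tau(b^*yb)\le4\eps$. As $\tau(q)$ can be arbitrarily small, $\tau(ybb^*)\le0$. The elements $bb^*$ are norm dense in $C_r^*(\mathbb F_2)_+$, so $y\le0$. Thus $z$ is tight.

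Let $z_0\in\widetilde M$ be the image of $z$ given by Proposition~\ref{tight}. It still satisfies the upper estimates in \eqref{flat}. Suppose that $z_0\in M$. Summing over partitions of unity into small projections of $\{s\}''$ gives $\tau(z_0)=1$. Doing the same in $\{t\}''$ gives $\tau(z_0)=0$, a contradiction.
\qed\end{example}

\begin{question}
Does every non-injective von Neumann algebra have a proper regular extension?
\end{question}

\subsection{Monotone complete vs order complete algebras}

Let $X:=\prod_{m\ge1}\mathbb Z_{m+1}$, and let $G:=\bigoplus_{m\ge1}\mathbb Z_{m+1}$ act on $X$ by translation. Consider the uniformly bounded families $a=(a_O)$, indexed by the orbits, such that $a_O\in B(\ell_2(O))$ and $x\mapsto\ip{a\delta_x}{\delta_{x+g}}$ is Borel for every $g\in G$. Identify two families if they agree on an invariant comeager set. The resulting C*-algebra $\mathcal M$ is the \emph{generic dynamics factor}. It is monotone complete; see \cite{SWW} and \cite{SW}.

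The recursion below is reminiscent of Todorcevic's walks on ordinals, and its dense sequence of strings is like the one in \cite{KST}.

\begin{theorem}\label{gd}
The algebra $\mathcal M$ contains an order Cauchy sequence of commuting symmetries which has no order limit.
\end{theorem}
\begin{proof}
Choose $t_n\in\prod_{m<n}\mathbb Z_{m+1}$ so that every finite string is an initial segment of $t_n$ for infinitely many $n$ of each parity. Define $z_n\colon X\to\{\pm1\}$ recursively. If $x$ extends $t_n$, put $z_n(x):=(-1)^n$. Otherwise put
\[z_n(x):=z_l(x),\qquad\text{where }l:=\max\{m<n:x_m\ne t_n(m)\}.\]
Then $z_n$ depends only on the coordinates below $n$. For comeager many $x$, the sequence $(z_n(x))$ takes both values infinitely often. We view $z_n$ as a multiplication operator in $\mathcal M$.

An \emph{$m$-line} is a coset in $X$ of the $m$-th summand of $G$. We claim that for $n\ge m$ the functions $z_n$ and $z_m$ differ in at most one point of each $m$-line. Argue by induction, and let $n>m$. If the points of the line differ from $t_n$ in a coordinate strictly between $m$ and $n$, then $z_n=z_l$ on the whole line, where $l$ is the largest such coordinate. Otherwise $z_n(x)=z_m(x)$ whenever $x_m\ne t_n(m)$. This proves the claim.

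For $N\le m$, let $e_{m,N}\in\mathcal M$ act on each $m$-line as the rank-one projection onto the indicator of $\{x:x_m\in\{0,\dots,N-1\}\}$. By the claim, $\|(z_n-z_k)e_{m,N}\|\le4/\sqrt N$ for $n,k\ge m$. Hence
\begin{equation}\label{cauchy}
\pm(z_n-z_k)\le p_{m,N}:=\frac8{\sqrt N}+2(1-e_{m,N})\qquad(n,k\ge m).
\end{equation}

Now let $y\in\mathcal M_{\sa}$. The Borel map $x\mapsto(\ip{y\delta_x}{\delta_{x+g}})_g\in\ell_2(G)$ is continuous on an invariant comeager set. Fix $x$ in this set, and a finitely supported unit vector $\xi\in\ell_2(x+G)$. Let $u_{m,i}$ denote translation by $i$ in the $m$-th coordinate. Continuity gives $\max_i\|[y,u_{m,i}]\xi\|\to0$ as $m\to\infty$.

For fixed $N$ and large $m$, the vector
\[\xi_m:=N^{-1/2}\sum_{i=0}^{N-1}u_{m,i-x_m}\xi\]
is a unit vector in the range of $e_{m,N}$. Since $u_{m,i}\xi\to0$ weakly for $0<|i|<N$, we obtain
\begin{equation}\label{limit}
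\ip{y\xi_m}{\xi_m}\to\ip{y\xi}{\xi}\qquad\text{and}\qquad\ip{p_{m,N}\xi_m}{\xi_m}=\frac8{\sqrt N}.
\end{equation}

Suppose that $y\le p_{m,N}$ for all $N\le m$. These countably many inequalities hold on a common invariant comeager set. By \eqref{limit}, $y\le8/\sqrt N$ for every $N$. Thus the $p_{m,N}$ have infimum zero, and $(z_n)$ is order Cauchy.

Suppose instead that $y$ is the order limit of $(z_n)$. Order intervals are order closed, so \eqref{cauchy} gives $\pm(y-z_m)\le p_{m,N}$. Apply \eqref{limit} to $\xi=\delta_x$. As $z_m$ is constant on $m$-lines and $N$ is arbitrary, we get $z_m(x)\to\ip{y\delta_x}{\delta_x}$ for comeager many $x$, a contradiction.
\end{proof}

Combining this with Corollary~\ref{chain} and Theorem~\ref{sep} yields the following.

\begin{corollary}
The generic dynamics factor has a proper regular extension. It is not isomorphic to the regular monotone completion of any separable unital C*-algebra.
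\end{corollary}

\section{Directed order compactness without atoms}\label{s5}

A set is \emph{directed order compact} if every net in it has a subnet which directed order converges to a point of the set. An element $x>0$ is an \emph{atom} if $[0,x]\subseteq\mathbb Rx$. In \cite[Example~4.47]{B}, auxiliary scalar coordinates control a measure and make the order intervals directed order compact. These coordinates are themselves atoms, and \cite[Question~4.32]{B} asks whether atoms can be avoided altogether. We iterate that construction, so that every controlling coordinate is the mass of another diffuse measure.

\begin{theorem}
There is a nonzero Archimedean order unit space which has no atoms and whose order intervals are directed order compact.
\end{theorem}
\begin{proof}
Let $Y$ be the space of real dyadic martingales $f=(f_k)_{k\ge0}$ on $\{0,1\}^{\N}$ with
\[\|f\|:=\sup_k(2/3)^k\|f_k\|_\infty<\infty.\]
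For $k\ge1$ put $d_kf:=(2/3)^k(f_k-f_{k-1})$. Then $\|d_kf\|_\infty\le2\|f\|$ and $\|f\|\le|f_0|+3\sup_k\|d_kf\|_\infty$.

Let $Y_+$ be the set of nonnegative martingales in $Y$. Each $\mu\in Y_+$ corresponds to a measure giving mass at most $(3/4)^k\|\mu\|$ to every cylinder of length $k$. This measure is diffuse. If $\mu\ne0$, restricting it to a suitable clopen set and its complement gives $\mu=\mu'+\mu''$, with $\mu',\mu''\in Y_+$ linearly independent.

Let $E:=\ell_\infty(\N,Y)$. For $x=(x^n)\in E$ write $t_n(x):=x^n_0$, and put $c(n,k):=2^n3^k$. Declare $x\ge0$ if there are \emph{witnesses} $\mu^n\in Y_+$ such that
\[\mu^n_0=t_n(x),\qquad\|d_k(x^n-\mu^n)\|_\infty\le t_{c(n,k)}(x)\qquad(n,k\ge1).\]
This defines a convex cone $E_+$. It is proper, since a positive $x$ with all $t_n(x)=0$ is zero. Using constant witnesses, we see that
\begin{equation}\label{suff}
x\ge0\quad\text{whenever}\quad t_n(x)\ge0\ \text{ and }\ \|d_kx^n\|_\infty\le t_{c(n,k)}(x)\ \text{ for all }n,k.
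\end{equation}

By \emph{pointwise} convergence we mean convergence of each $x^n_k$. Closed balls of $E$ are pointwise compact. Witnesses of a bounded positive net are bounded, so $E_+$ is closed under bounded pointwise limits. In particular, $E$ is Archimedean.

By \eqref{suff}, the sequence $u:=(1,1,\dots)$ of constant martingales is an order unit. Let $0\le x\le u$, and let $\mu^n$ and $\nu^n$ be witnesses for $x$ and $u-x$. Then $\|x^n-\mu^n\|\le3$ and $\|\mu^n+\nu^n-1\|\le3$. Hence $\|\mu^n\|\le4$ and $\|x\|\le7$. It follows that all order intervals are bounded and pointwise compact.

To get directed order compactness, it remains to show that a pointwise null net $(x_\alpha)$ in the unit ball is directed order null. Let $p_N\in E$ consist of constant martingales, equal to $1/N$ for $n\le N$ and to $3$ for $n>N$. This sequence is decreasing and pointwise null, so $p_N\downarrow0$. For $p_N\pm x_\alpha$, the conditions in \eqref{suff} involving $t_m$ with $m>N$ always hold. The remaining ones are finite in number and hold eventually. Thus eventually $\pm x_\alpha\le p_N$.

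Finally, let $x>0$ have witnesses $\mu^n$. Choose $m$ with $t_m(x)>0$, and split $\mu^m=\mu'+\mu''$ as above. Define $y\in E$ as follows. Put $y^m:=\mu'$. If $m=c(n,k)$ for some $(n,k)$, which is then unique, let $y^n$ be the martingale of mean zero whose only possibly nonzero difference is
\[d_ky^n:=\frac{\mu'_0}{t_m(x)}\,d_k(x^n-\mu^n).\]
Let all other coordinates of $y$ be zero.

Then $y\ge0$, with witness $\mu'$ at $m$ and zero elsewhere. Also $x-y\ge0$, with witness $\mu''$ at $m$ and $\mu^j$ at every $j\ne m$. Interchanging $\mu'$ and $\mu''$ gives a second element of $[0,x]$, linearly independent of $y$. So $x$ is not an atom.
\end{proof}

\end{document}
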